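\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\wW}{\mathcal{W}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A sharp fluctuation bound for level-cut Gaussian media\\ and applications to homogenisation}
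\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove optimal estimates in stochastic homogenisation for coefficients that are discontinuous functions of a stationary Gaussian field, such as the two-phase media obtained by cutting the field at a level. No mixing is assumed, and correlations enter only through the operator norm of the covariance. This removes the Lipschitz assumption from the rates of Gloria--Neukamm--Otto for symmetric equations, and improves those rates when the covariance oscillates. For the Cahn--Berk medium, built from the monochromatic random wave, we prove a central limit theorem at scale $\eps^{(d-1)/2}$. For a cut at a non-zero level, we deduce that the critical dimension for correctors is three at every contrast.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article establishes a sharp bound on the centred moments of large-scale averages such as
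\begin{equation}\label{e:form}
R^{-d}\int_{\R^d} g(x/R)\cdot A\big(G(x)\big)\,\nabla u(x)\,dx\;.
\end{equation}
Here $d\ge2$, $G$ is a stationary Gaussian field, $g$ is a test function, and $u$ solves an elliptic equation with coefficient $a=A(G)$. The function $A$ is allowed to jump, the basic example being
\begin{equation}\label{e:cut}
A(s)=a_1\,\Id\ \text{ for } \ell_1\le s<\ell_2\;,\qquad A(s)=a_2\,\Id\ \text{ otherwise}.
\end{equation}
The size of \eqref{e:form} governs the rate at which the composite described by $a$ homogenises.

\subsection{Motivation}

Cutting a Gaussian field at one or two levels is a standard way to model a two-phase material. Cahn \cite{Cah65} described the pattern of spinodal decomposition by an excursion set of the \emph{monochromatic wave}, the Gaussian field whose spectral measure is the uniform probability measure $\fs$ on the unit sphere. Berk \cite{Ber87} introduced the two-level cut \eqref{e:cut}. Bounds and simulations for the conductivity of level-cut media can be found in \cite{RT95}.

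Qualitative homogenisation of these media follows from \cite{Koz79,PV81}. Given a smooth compactly supported vector field $f$, the solution $u_\eps$ of the first equation in
\begin{equation}\label{e:pde}
-\nabla\cdot a(\cdot/\eps)\nabla u_\eps=\nabla\cdot f\;,\qquad -\nabla\cdot\bar a\nabla\bar u=\nabla\cdot f\;,\qquad \nabla u_\eps,\nabla\bar u\in L^2(\R^d)\;,
\end{equation}
converges to the solution $\bar u$ of the second, where $\bar a$ is a constant matrix. The problem we address is to find the rate of convergence and the size of the fluctuations.

There are two approaches to such questions. The first relies on mixing. It gives algebraic rates and large-scale regularity \cite{AS16,AM16}, and optimal rates under a finite range of dependence \cite{AKM19,GO15}. It needs no regularity of $A$. However, the fields of Cahn and Berk are analytic, so that their restriction to one ball determines them everywhere.

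The second approach relies on functional inequalities and goes back to \cite{NS98,GO11}. Using the multiscale inequalities of \cite{DG20}, Gloria, Neukamm and Otto \cite{GNO20,GNO21} obtained optimal rates when $A$ is \emph{Lipschitz} and the covariance of $G$ decays like a power. Duerinckx, Fischer and Gloria \cite{DFG22} identified the limiting fluctuations for $A\in C^2_b$ and power-law covariances. See also \cite{FO17} and \cite[Section~3.2.3]{AK22}. These works need regularity of $A$. In fact, a two-valued field satisfies no Poincar\'e inequality with the functional derivative $\partial/\partial a$: if $\vartheta'$ vanishes at both values, then $\int_{B_1}\vartheta(a)$ has zero derivative but need not be constant. In addition, these estimates use the absolute value of the covariance. For the monochromatic wave and Lipschitz $A$, \cite[Theorem~3]{GNO21} gives an error $\eps^{1/4}$ for $d=2$ and $\eps^{1/2}$ for $d=3$.

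To our knowledge, optimal rates were therefore not known for level-cut media with long-range correlations, nor for the monochromatic wave with smooth $A$. We obtain both. The two rates just quoted become $\eps^{1/2}$ and $\eps|\log\eps|^{1/2}$, and they hold when $A$ has jumps. The field $G$ need not be differentiable, so the interface between the phases may be fractal.

\subsection{Statement of the main bound}

Fix $\lambda\in(0,1)$, $\gamma\in(0,2]$, $\beta\in(0,d]$ and $K\ge1$. For $z\in\Z^d$, let $Q_z$ be the unit cube centred at $z$.

\begin{assumption}\label{as:G}
$G$ is a continuous centred stationary Gaussian field on $\R^d$ whose covariance $c$ satisfies $c(0)=1$ and $1-c(x)\le K|x|^\gamma$. For every $R\ge1$ and every choice of points $x_z\in Q_z$, the matrix $\big(c(x_z-x_{z'})\big)_{|z|,|z'|<R}$ has operator norm at most $KR^{d-\beta}$.
\end{assumption}

Let $\hH$ be the Cameron--Martin space of $G$. By duality, the last condition is equivalent to
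\begin{equation}\label{e:CM}
\sum_{|z|<R}\sup_{Q_z}|h|^2\le KR^{d-\beta}\|h\|_\hH^2\;,\qquad h\in\hH\;,\quad R\ge1\;.
\end{equation}
In particular $\hH$ contains no plane wave. The spectral measure thus has no atom, and $G$ is ergodic.

\begin{rmk}\label{rmk:examples}
By Schur's test, \eqref{e:CM} holds if $|c(x)|\lesssim(1+|x|)^{-\beta}$ with $\beta<d$. It holds with $\beta=d$ if $c$ is bounded by an integrable power. It also holds if the spectral measure $\nu_G$ has compact support and $\sup_k\nu_G(B_r(k))\lesssim r^\beta$, by the following argument of Agmon--H\"ormander type \cite{AH76}.

Write $h(x)=\int e^{ik\cdot x}u(k)\,\nu_G(dk)$ with $\|u\|_{L^2(\nu_G)}=\|h\|_\hH$. Let $\zeta$ be a Schwartz function with Fourier support in $B_1$ and $|\zeta|\ge1$ on $B_{2\sqrt d}$. The Plancherel theorem and the Cauchy--Schwarz inequality give $\|\zeta(\cdot/R)h\|_{L^2}^2\lesssim R^{d-\beta}\|h\|^2_\hH$. Since $\zeta(\cdot/R)h$ has bounded Fourier support, \eqref{e:CM} follows.

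Thus the monochromatic wave has $\beta=d-1$, although its covariance decays only like $|x|^{-(d-1)/2}$.
\end{rmk}

\begin{assumption}\label{as:A}
$A$ maps $\R$ to the symmetric matrices, and $\lambda\Id\le A\le\Id$. On every interval of length $1/K$, one of the two functions $s\mapsto\pm A(s)+Ks\,\Id$ is non-decreasing in the sense of quadratic forms.
\end{assumption}

This covers all monotone functions and all Lipschitz functions. It also covers all scalar right-continuous piecewise Lipschitz functions with finitely many jumps, and in particular \eqref{e:cut}.

We recall the extended corrector $\Psi=(\phi,\sigma)$ of a stationary ergodic field $a$ from \cite[Definition~2]{GNO21}. Its gradient is stationary, centred and square integrable, and $R^{-2}\fint_{B_R}|\Psi|^2\to0$ almost surely. With $w_i=e_i+\nabla\phi_i$, $\bar ae_i=\E[aw_i]$ and $q_i=aw_i-\bar ae_i$, it satisfies
\begin{equation}\label{e:corrector}
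\nabla\cdot aw_i=0\;,\qquad \partial_k\sigma_{ijk}=q_{ij}\;,\qquad \sigma_{ijk}=-\sigma_{ikj}\;,\qquad-\Delta\sigma_{ijk}=\partial_jq_{ik}-\partial_kq_{ij}\;.
\end{equation}
We normalise it by $\int_{B_1}\Psi=0$.

A \emph{datum} is a pair $\sd=(g,f)$ of vector fields. We call $w$ a \emph{$\sd$-field} in an open set if $w-g$ is a gradient and $\nabla\cdot(aw+f)=0$ there. For example, $w_i$ is an $(e_i,0)$-field. For $\sd\in L^2(\R^d)$ there is a unique $\sd$-field in $L^2(\R^d)$, which we denote by $w[\sd]$. For data and test functions we write $g_R=g(\cdot/R)$. Finally, $J_q$ is the projection onto the $q$-th Wiener chaos.

\begin{thm}\label{thm:main}
Let $a=A(G)$, where $G$ and $A$ satisfy Assumptions~\ref{as:G} and~\ref{as:A}. Let $\sd$ and $\sd'=(g',f')$ be smooth compactly supported data. Let $w$ be either $w[\sd_R]$ or one of the $w_i$, and set
\begin{equation}\label{e:F}
F_R=R^{-d}\int_{\R^d}(ag'_R+f'_R)\cdot w\;.
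\end{equation}
Then for all $p\ge2$ and $R\ge1$,
\begin{equation}\label{e:main}
\big(\E|F_R-\E F_R|^p\big)^{1/p}\le CR^{-\beta/2}\;.
\end{equation}
Moreover, there is $\kappa>0$ such that for all $n\ge1$,
\begin{equation}\label{e:tail}
\sum_{q>n}\E|J_qF_R|^2\le Cn^{-\kappa}R^{-\beta}\;.
\end{equation}
The constants depend only on $d,\lambda,\gamma,\beta,K,p$ and on bounds for the supports and $C^1$ norms of the data.
\end{thm}

\begin{rmk}
The theorem covers averages of $\nabla\phi_i$ and $q_i$, and the observables $\int f'\cdot\nabla u_\eps$ with $R=1/\eps$. For monotone $A$, the constants depend on $A$ only through $\lambda$. On the other hand, \cite{GNO21} also treats non-symmetric systems and obtains stretched exponential moments, which we do not.
\end{rmk}

\subsection{Applications to homogenisation rates}

Define
\begin{equation*}
\mu(r)=(1+r)^{1-\beta/2}\ \text{ if }\beta<2\;,\qquad \mu(r)=\log^{1/2}(2+r)\ \text{ if }\beta=2\;,\qquad\mu(r)=1\ \text{ if }\beta>2\;.
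\end{equation*}

\begin{thm}\label{thm:rate}
Under Assumptions~\ref{as:G} and~\ref{as:A}, for almost all $x,y\in\R^d$,
\begin{equation}\label{e:growth}
\E|\Psi(x)-\Psi(y)|^2\lesssim\mu(|x-y|)^2\;.
\end{equation}
If $\beta>2$, then up to an additive random constant $\Psi$ is stationary and square integrable. For every ball $B$ and $\eps\in(0,1)$, the solutions of \eqref{e:pde} satisfy
\begin{equation}\label{e:rate}
\E\big\|\nabla u_\eps-\partial_i\bar u\,w_i(\cdot/\eps)\big\|^2_{L^2(\R^d)}+\E\inf_{b\in\R}\|u_\eps-\bar u-b\|^2_{L^2(B)}\lesssim_{f,B}\eps^2\mu(1/\eps)^2\;.
\end{equation}
\end{thm}

For the monochromatic wave we identify the limiting fluctuations of two kinds of observables. To each we attach a matrix field $\Phi$:
\begin{align}
F_R&=R^{-d}\int g'_R\cdot(a-\bar a)w_i\;, &\Phi&=g'\otimes e_i\;,\label{e:obs1}\\
F_R&=\int f'\cdot\nabla u_{1/R}\;, &\Phi&=\nabla\bar u'\otimes\nabla\bar u\;.\label{e:obs2}
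\end{align}
Here $g'$ and $f'$ are smooth with compact support, and $\bar u'$ is the homogenised solution with $f'$ in place of $f$. The field $(a-\bar a)w_i$ is the homogenisation commutator of \cite{DGO20}.

\begin{thm}\label{thm:wave}
Let $G$ be the monochromatic wave, so that $\beta=d-1$, and let $A$ satisfy Assumption~\ref{as:A}.
\begin{enumerate}
\item[(i)] There is a matrix-valued function $m\in L^2(\fs)$ such that, for every observable \eqref{e:obs1} or \eqref{e:obs2}, $R^{(d-1)/2}(F_R-\E F_R)$ converges in law and with all moments to a centred Gaussian of variance
\begin{equation*}
\Sigma(\Phi)=\frac1{2|S^{d-1}|}\int_{S^{d-1}}\int_{\xi^\perp}\big|\widehat\Phi(k):m(\xi)\big|^2\,dk\;\fs(d\xi)\;.
\end{equation*}
\item[(ii)] Let $A$ be given by \eqref{e:cut} with $a_1\ne a_2$ and $-\infty\le\ell_1<0<\ell_2\le\infty$, at least one level being finite. Then $\Sigma(\Phi)>0$ whenever $\int\Phi$ is symmetric, positive semi-definite and non-zero. Moreover, for large $R$,
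\begin{equation}\label{e:lower}
\fint_{B_R}\fint_{B_R}\E|\Psi(x)-\Psi(y)|^2\,dx\,dy\asymp\mu(R)^2\;.
\end{equation}
Hence a stationary square integrable extended corrector exists if and only if $d\ge4$. If $d=2$, $\nabla\cdot f\ne0$ and $B$ contains the support of $f$, then the second term in \eqref{e:rate} is of exact order $\eps$ as $\eps\to0$.
\end{enumerate}
\end{thm}

\begin{rmk}
Part (ii) includes Berk's symmetric two-level cut and every one-level cut at a non-zero level, with no restriction on the contrast. For the cut at level zero, Theorems~\ref{thm:main}, \ref{thm:rate} and~\ref{thm:wave}(i) apply, but we do not prove that $\Sigma\ne0$.
\end{rmk}

\subsection*{Notations}

We realise $G$ as the identity map on $\Omega=C(\R^d)$, and $\|\cdot\|_p$ always means the norm of $L^p(\Omega)$. The first chaos variable associated with $h\in\hH$ is $I(h)$, and $D$ is the Malliavin derivative; see \cite{Nua06}. The Ornstein--Uhlenbeck semigroup is
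\begin{equation*}
P_tF(G)=\E'F(e^{-t}G+\tau_tG')\;,\qquad\tau_t=\sqrt{1-e^{-2t}}\;,
\end{equation*}
where $\E'$ integrates an independent copy $G'$. For a Borel function $W\ge0$ on $\Omega$, we define the universally measurable function
\begin{equation*}
W^*(G)=\sup_{\|h\|_\hH\le1}W(G+h)\;.
\end{equation*}

We write $\scal{x}=1+|x|$ and $\widehat\Phi(k)=\int e^{ik\cdot x}\Phi(x)\,dx$. The cube $3Q$ has the same centre as $Q$ and three times its side. Repeated indices are summed. A \emph{coefficient field} is a measurable symmetric matrix field between $\lambda\Id$ and $\Id$. Constants in $\lesssim$ may depend on the parameters listed in Theorem~\ref{thm:main} and on fixed test functions, but never on $\|A'\|_{L^\infty}$. The letter $\alpha$ denotes a small positive exponent which may change from line to line.

\subsection*{Organisation of the article}

Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main}. Theorems~\ref{thm:rate} and~\ref{thm:wave} are derived in Section~\ref{sec:app}. The regularity estimates listed in Section~\ref{sec:reg} are established in Appendix~\ref{sec:appendix}.

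\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $A_\eta$ be a mollification of $A$ at scale $\eta\le1/(4K)$. It satisfies Assumption~\ref{as:A} with $2K$ in place of $K$. Since $A$ has at most countably many discontinuities, $A_\eta(G)\to A(G)$ almost everywhere on $\Omega\times\R^d$. By the energy estimate, the corresponding fields $w_i$ and $w[\sd]$ converge in mean square, and so does $F_R$. It therefore suffices to prove Theorem~\ref{thm:main} for smooth $A$ with bounded derivative, with constants that do not depend on $\|A'\|_{L^\infty}$.

For such $A$, the derivative of $F_R$ in a direction $h\in\hH$ is $R^{-d}\int h\,w'\cdot A'(G)w$, where $w'=w[\sd'_R]$. As $A$ approaches a step function, two difficulties appear. First, $A'(G)$ concentrates on the interface, where $w$ and $w'$ may be singular and need not have traces. Second, we cannot resample $G$ near a piece of the interface, because $\hH$ may contain no compactly supported function.

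We deal with the first difficulty by a deterministic lemma. It dominates $w\otimes w$, for \emph{all} local solutions $w$ at once, by the derivative of a single bounded monotone functional $S$ of the coefficient. Along a line $G+sh$ on which the coefficient is locally monotone, the singular term then integrates to an increment of $S$, which is small. The semigroup $P_t$ supplies such an integration, over a length $\tau_t$. Because of the second difficulty, the shift by $sh$ changes the medium everywhere. We therefore need regularity estimates that are uniform over the unit ball of $\hH$, and these come from Gaussian isoperimetry.

Integrating the derivative of a monotone trace is the idea behind Wegner's estimate \cite{Weg81}. Gaussian interpolation has been applied to topological functionals of smooth level sets in \cite{BMR20,BMM23}.

\subsection{Some regularity bounds}\label{sec:reg}

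We use Meyers' estimate \cite{Mey63} in the following form. There is $p_0=p_0(d,\lambda)>2$ such that, for every coefficient field $a$, the equation $-\nabla\cdot(a\nabla v+f)=f_0$ in $B_2$ implies
\begin{equation}\label{e:meyers}
\|\nabla v\|_{L^{p_0}(B_1)}\lesssim\|\nabla v\|_{L^2(B_2)}+\|f\|_{L^\infty(B_2)}+\|f_0\|_{L^2(B_2)}\;.
\end{equation}
We set $\theta=\frac12-\frac1{p_0}$.

By Assumption~\ref{as:A}, the variation of $A$ on unit intervals is uniformly bounded. Hence the function $o_\delta(s)=\sup_{|s'-s|\le\delta}|A(s')-A(s)|$ satisfies
\begin{equation}\label{e:osc}
\E\,o_\delta(G(x))\lesssim\delta\;,\qquad\delta\in(0,1)\;.
\end{equation}

The next three statements do not require $A$ to be smooth. Their proofs are in Appendix~\ref{sec:appendix}. For two coefficient fields, let $\dist(a,\tilde a)=\int\scal{x}^{-d-1}|a-\tilde a|\,dx$.

\begin{lem}\label{le:conc}
Let $\Theta$ be a real function of the coefficient field with $|\Theta(a)-\Theta(\tilde a)|\le C_0\dist(a,\tilde a)^{\alpha_0}$, where $\alpha_0>0$. Set $\Theta_R(G)=\Theta\big(A(G(R\,\cdot))\big)$. For every $s\in(0,\beta)$ there are $\alpha,C>0$, depending on $\Theta$ only through $C_0$ and $\alpha_0$, such that for all $R\ge1$,
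\begin{equation*}
\P\Big(\sup_{\|h\|_\hH\le1}|\Theta_R(G+h)-\E\Theta_R|>CR^{-\alpha}\Big)\le Ce^{-R^s/C}\;.
\end{equation*}
\end{lem}

\begin{prop}\label{pr:lip}
For every $s\in(0,\beta)$ there are a constant $C$ and a Borel function $r:\Omega\to[1,\infty]$ with $\P(r^*>R)\le Ce^{-R^s/C}$ and the following property. If $\nabla\cdot a\nabla u=0$ in $B_R$, then
\begin{equation*}
\fint_{B_\rho}|\nabla u|^2\le C\fint_{B_R}|\nabla u|^2\qquad\text{whenever } r\le\rho\le R\;.
\end{equation*}
\end{prop}

We take $s=\beta/2$ and put $r_z=r(G(\cdot+z))$. All moments of $r_z^*$ are bounded. If $u$ is $a$-harmonic in $B_R(z)$ and $1\le\rho\le R$, then
\begin{equation}\label{e:mv}
\|\nabla u\|_{L^2(B_\rho(z))}\lesssim(r_z\rho/R)^{d/2}\|\nabla u\|_{L^2(B_R(z))}\;.
\end{equation}

\begin{lem}\label{le:pointwise}
Let $\sd$ be a smooth compactly supported datum. Almost surely, for all $z\in\Z^d$ and $R,\rho\ge1$,
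\begin{gather}
\|w_i\|_{L^2(3Q_z)}\lesssim r_z^{d/2}\;,\qquad\|w[\sd_R]\|_{L^2(3Q_z)}\lesssim(r_0r_z)^{d/2}\scal{z/R}^{-d}\;,\label{e:pointwise}\\
\|w[\sd_R]\|_{L^2(B_\rho^c)}\lesssim r_0^{d/2}R^d\rho^{-d/2}\;.\label{e:exterior}
\end{gather}
\end{lem}

\subsection{The bound on the interface}

We start with the deterministic lemma. Let $Q=Q_0$, and regard $3Q$ also as a torus. Fix a datum $\sd=(g,f)$ on $3Q$ with $\|\sd\|_{L^\infty}\le1$. For a coefficient field $a$ on $3Q$, let $L=-\nabla\cdot a\nabla$ with periodic boundary conditions. Let $(\omega_j)_{j\ge1}$ be its non-zero eigenvalues and $\psi_j$ the corresponding orthonormal eigenfunctions. The min-max principle gives $\omega_j\asymp j^{2/d}$. Define
\begin{equation*}
S(a)=\min_{v\text{ periodic}}\int_{3Q}\Big((g+\nabla v)\cdot a(g+\nabla v)+2f\cdot\nabla v\Big)-\frac1{d+1}\sum_{j\ge1}\omega_j^{-d-1}\;.
\end{equation*}
Let $w_\circ$ be the value of $g+\nabla v$ at the minimiser, and set
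\begin{equation*}
\Gamma_a=w_\circ\otimes w_\circ+\sum_{j\ge1}\omega_j^{-d-2}\,\nabla\psi_j\otimes\nabla\psi_j\;.
\end{equation*}

\begin{lem}\label{le:S}
The following hold with constants depending only on $d$ and $\lambda$.
\begin{enumerate}
\item[(i)] If $s\mapsto a_s$ is a $C^1$ curve of coefficient fields in $L^\infty$, then $\frac d{ds}S(a_s)=\int_{3Q}\dot a_s:\Gamma_{a_s}$.
\item[(ii)] We have $\|\Gamma_a\|_{L^{p_0/2}(3Q)}\lesssim1$ and $|S(a)-S(\tilde a)|\lesssim\|a-\tilde a\|^{2\theta}_{L^1(3Q)}$.
\item[(iii)] If $b\ge0$ and $w$ is a $b\sd$-field in the interior of $3Q$, then, as quadratic forms,
\begin{equation*}
w\otimes w\lesssim\big(b^2+\|w\|^2_{L^2(3Q)}\big)\,\Gamma_a\qquad\text{almost everywhere on }Q\;.
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
(i) The derivative of the minimum is $\int w_\circ\cdot\dot aw_\circ$. On functions of mean zero we have $L^{-1}=(-\Delta)^{-1/2}T_a^{-1}(-\Delta)^{-1/2}$, where $T_a$ is bounded, coercive and linear in $a$. So $a\mapsto L^{-1}$ is smooth with values in the Schatten class of order $d+1$. The derivative of $\operatorname{tr}L^{-d-1}$ is therefore $-(d+1)\sum_j\omega_j^{-d-2}\int\nabla\psi_j\cdot\dot a\nabla\psi_j$.

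(ii) By \eqref{e:meyers} on the torus, $\|w_\circ\|_{L^{p_0}}\lesssim1$ and $\|\nabla\psi_j\|_{L^{p_0}}\lesssim\omega_j$. Since $\sum_j\omega_j^{-d}<\infty$, the first bound follows. For the second, integrate (i) along the segment from $a$ to $\tilde a$, and use H\"older's inequality and $|a-\tilde a|\le1$.

(iii) Write $w-bw_\circ=\nabla u$, where $u$ has mean zero and is $a$-harmonic in the interior of $3Q$. Let $\zeta$ be a cutoff supported in this interior and equal to $1$ on $2Q$. Then $\zeta u$ is a periodic $H^1$ function, and $\|\zeta u\|_{L^2}\lesssim b+\|w\|_{L^2(3Q)}$.

We now use the wave equation as in \cite{CGT82}. Since $a\le\Id$, the operator $\cos(t\sqrt L)$ enlarges supports by at most $|t|$; for measurable coefficients see \cite{Sik04}. Let $\psi\in L^2(Q)$ and $|t|<\frac12$. The function $\psi^t=\int_0^t(t-s)\cos(s\sqrt L)\psi\,ds$ is supported inside $2Q$ and satisfies $L\psi^t=(1-\cos(t\sqrt L))\psi$. Therefore
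\begin{equation*}
\int\psi\,\big(1-\cos(t\sqrt L)\big)(\zeta u)=\int\nabla\psi^t\cdot a\nabla u=0\;.
\end{equation*}
Thus $\cos(t\sqrt L)(\zeta u)=u$ on $Q$. Average this identity against an even probability density $\chi\in C_c^\infty(-\frac12,\frac12)$. With $u_j=\int\zeta u\psi_j$, we obtain
\begin{equation*}
\nabla u=\sum_{j\ge1}\widehat\chi(\sqrt{\omega_j})\,u_j\,\nabla\psi_j\qquad\text{on }Q\;.
\end{equation*}
As $\widehat\chi$ decays rapidly, the Cauchy--Schwarz inequality gives, for every $e\in\R^d$,
\begin{equation*}
(e\cdot\nabla u)^2\lesssim\|\zeta u\|_{L^2}^2\sum_{j\ge1}\omega_j^{-d-2}(e\cdot\nabla\psi_j)^2\qquad\text{on }Q\;.
\end{equation*}
Since $w=bw_\circ+\nabla u$, this proves (iii).
\end{proof}

The following proposition is the heart of the argument. With $\kappa=0$, the time integral in the proof of Theorem~\ref{thm:main} would diverge logarithmically, so any positive $\kappa$ is enough.

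\begin{prop}\label{pr:key}
Let $A$ be smooth and $z\in\Z^d$. Let $\sd$ be a deterministic bounded datum and $w$ a random $\sd$-field in the interior of $3Q_z$. Suppose that, for some Borel function $W$,
\begin{equation*}
\|\sd\|_{L^\infty(3Q_z)}+\|w\|_{L^2(3Q_z)}\le W\qquad\text{almost surely.}
\end{equation*}
Let $(\sd',w',W')$ be another such triple. Then for every $p\ge2$ there is $\kappa\in(0,1)$ such that for all $t>0$,
\begin{equation*}
\Big\|P_t\int_{Q_z}|w'\cdot A'(G)w|\,\Big\|_p\lesssim\tau_t^{\kappa-1}\,\|W^*\|_{12p}\,\|(W')^*\|_{12p}\;.
\end{equation*}
\end{prop}

\begin{proof}
In this proof $|A'|=((A')^2)^{1/2}$ is the matrix absolute value. By the Cauchy--Schwarz inequality, it suffices to show that
\begin{equation*}
\|P_tZ\|_p\lesssim\tau_t^{\kappa-1}\|W^*\|^2_{12p}\;,\qquad\text{where }Z=\int_{Q_z}w\cdot|A'(G)|w\;.
\end{equation*}
Put $\delta=\tau_t/(2K)$.

\medskip\noindent\textit{Step 1. Localisation.}
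Let $\mathcal D_n$ be the partition of $Q_z$ into $2^{nd}$ cubes of side $2^{-n}$. For a cube $Q$ with centre $x_Q$, let $h_Q=c(\cdot-x_Q)$, which is a unit vector of $\hH$. Choose $n_0\lesssim1$ so that $\frac12\le h_Q\le1$ on $3Q$ whenever $Q\in\mathcal D_n$ and $n\ge n_0$.

Let $E_Q$ be the event that $G$ oscillates by at most $1/(2K)$ on $3Q$. Let $n(G)$ be the least $n\ge n_0$ such that $E_Q$ holds for all $Q\in\mathcal D_n$, and put $\Lambda=2^{(d+1)n(G)}$. This is bounded by a constant times a power of $1+[G]_{C^{\gamma/4}(3Q_z)}$. The seminorm has Gaussian tails, and it is bounded on the unit ball of $\hH$, since $|h(x)-h(y)|^2\le2(1-c(x-y))\|h\|_\hH^2$. Hence all moments of $\Lambda^*$ are bounded.

For each $Q$, we transplant Lemma~\ref{le:S} to $3Q$ by a change of variables. We use the datum $\sd/\|\sd\|_{L^\infty(3Q_z)}$, or $0$ if $\sd=0$. Denote the resulting objects by $S^Q$ and $\Gamma^Q$, and set
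\begin{equation*}
Y_Q(G)=\mathbf 1_{E_Q}\fint_{3Q}|A'(G)|:\Gamma^Q_{A(G)}\;.
\end{equation*}
On $E_Q$, Lemma~\ref{le:S}(iii) gives $\int_Qw\cdot|A'(G)|w\lesssim W^2Y_Q$. Summing over $Q\in\mathcal D_{n(G)}$, we get almost surely
\begin{equation}\label{e:local}
Z\lesssim\sum_{n\ge n_0}2^{-(d+1)n}\sum_{Q\in\mathcal D_n}W^2\Lambda Y_Q\;.
\end{equation}

\medskip\noindent\textit{Step 2. Integration along a line.}
Fix $Q$, and write $h=h_Q$ and $a_s=A(G+sh)$. We claim that
\begin{equation}\label{e:line}
\int_0^\delta Y_Q(G+sh)\,ds\lesssim\delta+\Big(\fint_{3Q}o_\delta(G)\Big)^{2\theta}\;.
\end{equation}
The left side vanishes unless $G+sh\in E_Q$ for some $s\in[0,\delta]$. In that case all values of $G+sh$ on $3Q$, for all $s\in[0,\delta]$, lie in one interval of length $1/K$. By Assumption~\ref{as:A}, there is a sign $\iota$ such that $\iota A'\ge-K\Id$ on this interval. Looking at eigenvalues, we see that $|A'|\le\iota A'+2K\Id$ there. Since $\frac12\le h\le1$,
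\begin{equation*}
|A'(G+sh)|\le2h\,|A'(G+sh)|\le2\iota\,\dot a_s+4K\Id\qquad\text{on }3Q\;.
\end{equation*}
The matrix $\Gamma^Q$ is positive semi-definite. Lemma~\ref{le:S}(i) and (ii) thus give $Y_Q(G+sh)\le C\iota\frac d{ds}S^Q(a_s)+C'$. Integrating in $s$ and using (ii) again proves \eqref{e:line}.

The average in \eqref{e:line} is bounded by $1$, and its expectation is $O(\delta)$ by \eqref{e:osc}. So the left side of \eqref{e:line} has $L^{6p}$ norm $O(\delta^\kappa)$, with $\kappa=\min\{2\theta,\frac1{6p}\}$.

\medskip\noindent\textit{Step 3. The semigroup.}
Let $X\ge0$ be Borel. For $u\in[0,1]$, the Cameron--Martin formula for $G'$ gives
\begin{equation*}
P_tX(G)=\E'\Big[X(e^{-t}G+\tau_tG'+\tau_tuh)\,e^{-uI(h)(G')-u^2/2}\Big]\;.
\end{equation*}
Bound the exponential by $e^{|I(h)(G')|}$, and average over $u\in[0,1/(2K)]$. Since $e^{-t}G+\tau_tG'$ has the law of $G$, the Jensen and Cauchy--Schwarz inequalities yield
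\begin{equation*}
\|P_tX\|_p\lesssim\delta^{-1}\Big\|\int_0^\delta X(\cdot+sh)\,ds\Big\|_{2p}\;.
\end{equation*}
Take $X=W^2\Lambda Y_Q$. Along the segment of integration, $W\le W^*(G)$ and $\Lambda\le\Lambda^*(G)$. H\"older's inequality and Step~2 give $\|P_tX\|_p\lesssim\delta^{\kappa-1}\|W^*\|^2_{12p}$, uniformly in $Q$. It remains to sum \eqref{e:local}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For a function $X$ on $\R^d$, let $\cC X\in\hH$ represent the functional $h\mapsto\int hX$, whenever this functional is bounded. Fix $R\ge1$, and let
\begin{equation*}
V_0=\{z\in\Z^d:|z|<R\}\;,\qquad V_j=\{z\in\Z^d:2^{j-1}R\le|z|<2^jR\}\quad(j\ge1)\;.
\end{equation*}
Apply the Cauchy--Schwarz inequality and \eqref{e:CM} on each $V_j$, and then Minkowski's inequality. For random $X$ and $p\ge2$, this gives
\begin{equation}\label{e:sum}
\|\cC X\|_{L^p(\Omega;\hH)}\lesssim\sum_{j\ge0}(2^jR)^{d-\beta/2}\max_{z\in V_j}\Big\|\int_{Q_z}|X|\,\Big\|_p\;.
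\end{equation}

The next formula is the usual sensitivity computation, as in \cite{GNO21,DFG22}. We justify it because elements of $\hH$ may decay slowly.

\begin{lem}\label{le:derivative}
Let $A$ be smooth with bounded derivative, and let $w'=w[\sd'_R]$. Then for $t>0$,
\begin{equation}\label{e:derivative}
DP_tF_R=e^{-t}R^{-d}\,\cC P_t\big(w'\cdot A'(G)w\big)\;.
\end{equation}
\end{lem}

\begin{proof}
Fix $h$ with $\|h\|_\hH\le1$. A superscript $h$ means evaluation at $G+h$, which makes sense almost surely by the Cameron--Martin theorem. We first show that
\begin{equation}\label{e:difference}
F_R^h-F_R=R^{-d}\int w'\cdot(a^h-a)w^h\;.
\end{equation}
By \eqref{e:pointwise}, the integral of the absolute value of the integrand over $Q_z$ is at most
\begin{equation}\label{e:dominate}
C\|A'\|_{L^\infty}\,\scal{z/R}^{-d}\,(r_0^*r_z^*)^d\,\sup_{Q_z}|h|\;.
\end{equation}
By \eqref{e:CM}, these bounds are summable over $z$ in $L^2(\Omega)$.

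Write $w^h-w=\nabla\psi$, $w'=g'_R+\nabla v'$ and $k=(a^h-a)w^h$. Then $\nabla\cdot(a\nabla\psi+k)=0$, and \eqref{e:difference} is equivalent to
\begin{equation*}
\int(ag'_R+f'_R)\cdot\nabla\psi=\int\nabla v'\cdot k\;.
\end{equation*}
If $w=w[\sd_R]$, this follows by testing the equation for $\psi$ with $v'$, and the equation for $v'$ with $\psi$.

If $w=w_i$, we first subtract from these two test functions their means on $B_{2\rho}\setminus B_\rho$, and multiply them by a cutoff between $B_\rho$ and $B_{2\rho}$. By Poincar\'e's inequality, the resulting error is at most
\begin{equation*}
C\|w'\|_{L^2(B_\rho^c)}\big(\|\nabla\psi\|_{L^2(B_{2\rho})}+\|k\|_{L^2(B_{2\rho})}\big)\;.
\end{equation*}
The first factor is $O(\rho^{-d/2})$ by \eqref{e:exterior}. By \eqref{e:CM} and \eqref{e:pointwise}, $\E\|k\|^2_{L^2(B_{4\rho})}=O(\rho^{d-\beta})$. Caccioppoli's inequality and the sublinearity of $\psi=\phi_i^h-\phi_i$ then show that the second factor is $o(\rho^{d/2})$ in probability. Letting $\rho\to\infty$ proves \eqref{e:difference}.

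Now replace $h$ by $sh$, divide by $s$ and let $s\to0$. Random variables are continuous in probability under Cameron--Martin shifts, so $w^{sh}\to w$ in $L^2(Q_z)$ in probability. By the domination \eqref{e:dominate},
\begin{equation*}
s^{-1}(F_R^{sh}-F_R)\to R^{-d}\int h\,w'\cdot A'(G)w\qquad\text{in }L^2(\Omega)\;.
\end{equation*}
Since $(P_tF_R)^{sh}=P_t(F_R^{e^{-t}sh})$, this identifies $\scal{DP_tF_R,h}$. The right side of \eqref{e:derivative} is well defined by \eqref{e:sum} and Proposition~\ref{pr:key}. We conclude by letting $h$ range over a countable dense subset of the unit ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As explained above, we may take $A$ smooth. By \eqref{e:pointwise}, Proposition~\ref{pr:key} applies on each $Q_z$ with $W=C(r_0r_z)^{d/2}$ and $W'=W\scal{z/R}^{-d}$. Together with \eqref{e:derivative} and \eqref{e:sum}, it gives
\begin{equation}\label{e:DPt}
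\|DP_tF_R\|_{L^p(\Omega;\hH)}\lesssim e^{-t}\tau_t^{\kappa-1}\sum_{j\ge0}(2^jR)^{-\beta/2}\lesssim e^{-t}\tau_t^{\kappa-1}R^{-\beta/2}\;.
\end{equation}

Let $H$ be a bounded random variable and $p'$ the exponent conjugate to $p$. Gaussian integration by parts gives
\begin{equation*}
\scal{DP_tH,h}=e^{-t}\tau_t^{-1}\,\E'\big[H(e^{-t}G+\tau_tG')\,I(h)(G')\big]\;.
\end{equation*}
Hence $\|DP_tH\|_\hH\lesssim\tau_t^{-1}(P_t|H|^{p'})^{1/p'}$. Using the chaos expansion for the equality, we obtain
\begin{equation*}
\E\big[(F_R-\E F_R)H\big]=2\int_0^\infty\E\scal{DP_tF_R,DP_tH}\,dt\lesssim R^{-\beta/2}\|H\|_{p'}\int_0^\infty e^{-t}\tau_t^{\kappa-2}\,dt\;.
\end{equation*}
The last integral is finite because $\tau_t\asymp\sqrt t$ near $0$. This proves \eqref{e:main}. Finally, \eqref{e:DPt} with $p=2$ gives
\begin{equation*}
\sum_{q\ge1}(1-e^{-2q/n})\,\|J_qF_R\|_2^2=2\int_0^{1/n}\E\|DP_tF_R\|_\hH^2\,dt\lesssim n^{-\kappa}R^{-\beta}\;,
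\end{equation*}
and \eqref{e:tail} follows.
\end{proof}

\section{Application to homogenisation rates}\label{sec:app}

\subsection{Preliminaries}

For $g\in L^2(\R^d)$, set $\wW g=w[(g,-\bar ag)]$. This operator is linear and bounded on $L^2(\R^d)$. By uniqueness, the solutions of \eqref{e:pde} with $\eps=1/R$ satisfy
\begin{equation}\label{e:uW}
(\nabla u_\eps)_R=w[(0,f_R)]=\wW(\nabla\bar u)_R\;.
\end{equation}
We call a smooth vector field $g$ \emph{admissible} if $|g(x)|+\scal{x}|\nabla g(x)|\lesssim\scal{x}^{-d}$. Smooth compactly supported fields are admissible, and so is $\nabla\bar u$.

Let $g$ be admissible and $\wW g=g+\nabla v$. The equations \eqref{e:corrector} give the standard two-scale identity
\begin{equation*}
-\nabla\cdot a\nabla(v-\phi_ig_i)=\nabla\cdot\big((a\phi_i-\sigma_i)\nabla g_i\big)\;.
\end{equation*}
By the energy estimate,
\begin{equation}\label{e:twoscale}
\|\nabla(v-\phi_ig_i)\|_{L^2(\R^d)}+\|\wW g-g_iw_i\|_{L^2(\R^d)}\lesssim\big\||\Psi|\,|\nabla g|\big\|_{L^2(\R^d)}\;.
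\end{equation}

\subsection{Correctors and rates -- proof of Theorem~\ref{thm:rate}}

Let $\nu$ be the sum of the spectral measures of the components of $\nabla\Psi$. It is a finite measure. By \eqref{e:corrector}, $\nabla\sigma$ is the image of $q$ under a bounded Fourier multiplier. So Theorem~\ref{thm:main}, applied to $\nabla\phi$ and $q$, gives $\int|\widehat\varphi(Rk)|^2\nu(dk)\lesssim R^{-\beta}$ for $\varphi\in C_c^\infty$. Choosing $\varphi$ with $|\widehat\varphi|\ge1$ on $B_1$, we find
\begin{equation}\label{e:nu}
\nu(B_\rho)\lesssim\min\{\rho^\beta,1\}\;,\qquad\rho>0\;.
\end{equation}
Since $\nabla\Psi$ is a stationary gradient,
\begin{equation}\label{e:increment}
\E|\Psi(x)-\Psi(y)|^2=\int|e^{ik\cdot(x-y)}-1|^2\,|k|^{-2}\,\nu(dk)\;.
\end{equation}
We also have
\begin{equation}\label{e:layer}
\int\min\{R^2,|k|^{-2}\}\,\nu(dk)=2\int_{1/R}^\infty\rho^{-3}\nu(B_\rho)\,d\rho\;.
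\end{equation}
By \eqref{e:nu}, this is $O(\mu(R)^2)$, which proves \eqref{e:growth}. If $\beta>2$, then $\int|k|^{-2}\nu(dk)<\infty$, so $\nabla\Psi$ has a stationary square integrable primitive.

By our normalisation, $\E|\Psi(x)|^2\lesssim\mu(|x|)^2$. Apply \eqref{e:twoscale} to $g=(\nabla\bar u)_R$, and use \eqref{e:uW} and $\mu(R|x|)\lesssim\mu(R)\scal{x}$. This bounds the first term of \eqref{e:rate}. It gives the same bound for the gradient of $u_\eps-\bar u-\eps\phi_i(\cdot/\eps)\partial_i\bar u$. The bound on the second term follows by Poincar\'e's inequality on $B$. \qed

\subsection{The monochromatic wave -- proof of Theorem~\ref{thm:wave}}

As in \cite{DGO20,DFG22}, we approximate the Malliavin derivative by a stationary field times a slowly varying function. In order to use Proposition~\ref{pr:key}, we need this approximation on unit cubes and uniformly over shifts of $G$.

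\subsubsection{A local two-scale expansion}

\begin{lem}\label{le:local}
There are $\alpha>0$ and Borel functions $W_z$, with all moments of $W^*_z$ bounded uniformly in $z$, such that the following holds. If $g$ is admissible, $N,R\ge1$ and $|z|\le NR$, then almost surely
\begin{equation*}
\|\wW g_R-g_i(z/R)\,w_i\|_{L^2(3Q_z)}\lesssim_NR^{-\alpha}W_z\;.
\end{equation*}
\end{lem}

\begin{proof}
\textit{Step 1.} Keep $\bar a$ fixed, and define $\wW$ by the same formula for an arbitrary coefficient field $a$. Writing $\wW k=k+\nabla v_k$, let
\begin{equation*}
\Theta(a)=\sup\Big\{\inf_{b\in\R}\|v_k-b\|_{L^2(B_1)}\,:\,k\in C_c^\infty(B_1)^d,\ \|\nabla k\|_{L^\infty}\le1\Big\}\;.
\end{equation*}
For such $k$, \eqref{e:meyers} gives $\|\wW k\|_{L^{p_0}(\R^d)}\lesssim1$. It also gives $\|\nabla u\|_{L^2(B_1)}\lesssim\rho^{-d\theta}\|\nabla u\|_{L^2(B_\rho)}$ when $u$ is $a$-harmonic in $B_\rho$. By the duality \eqref{e:duality}, $\|\wW k\|_{L^2(B_\rho^c)}\lesssim\rho^{-d\theta}$. The energy estimate now shows that for all $\rho\ge2$,
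\begin{equation*}
|\Theta(a)-\Theta(\tilde a)|\lesssim\sup_k\|(a-\tilde a)\wW k\|_{L^2(\R^d)}\lesssim\big(\rho^{d+1}\dist(a,\tilde a)\big)^\theta+\rho^{-d\theta}\;.
\end{equation*}
Optimising in $\rho$, we see that Lemma~\ref{le:conc} applies to $\Theta$.

By \eqref{e:twoscale} and Theorem~\ref{thm:rate}, $\E\Theta_\rho\lesssim\mu(\rho)/\rho$. Let $\tilde r_z$ be the least dyadic scale from which on $\Theta_\rho(G(\cdot+z))\le C\rho^{-\alpha}$ holds at all dyadic $\rho$. For suitable $C$ and $\alpha\in(0,1)$, Lemma~\ref{le:conc} shows that all moments of $\tilde r_z^*$ are bounded. Since $\Theta$ is bounded,
\begin{equation}\label{e:Theta}
\Theta_{2^j}(G(\cdot+z))\lesssim(2^{-j}\tilde r_z)^\alpha\qquad\text{for all }j\ge0\;.
\end{equation}

\medskip\noindent\textit{Step 2.} Let $\zeta\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, and put $\zeta_j=\zeta(2^{-j}(\cdot-z))$. Fix $j_0\lesssim1$ with $3Q_z\subset B_{2^{j_0-3}}(z)$. For $j>j_0$, let
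\begin{equation*}
k_j=(\zeta_j-\zeta_{j-1})\big(g_R-g_R(z)\big)\;.
\end{equation*}
Then $2^j\|\nabla k_j\|_{L^\infty}\lesssim_N\min\{1,2^j/R\}$, and $\wW k_j$ is the gradient of an $a$-harmonic function in $B_{2^{j-2}}(z)$. By \eqref{e:mv}, Caccioppoli's inequality and \eqref{e:Theta},
\begin{equation*}
\|\wW k_j\|_{L^2(3Q_z)}\lesssim_Nr_z^{d/2}(2^{-j}\tilde r_z)^\alpha\min\{1,2^j/R\}\;.
\end{equation*}
The innermost piece $\zeta_{j_0}(g_R-g_R(z))$ has $L^2$ norm $O(1/R)$. Put $W_z=r_z^{d/2}\tilde r_z^\alpha$. Summing over $j\le J$ gives
\begin{equation*}
\big\|\wW(\zeta_Jg_R)-\wW(\zeta_Jg_R(z))\big\|_{L^2(3Q_z)}\lesssim_NR^{-\alpha}W_z\;.
\end{equation*}

Let $J\to\infty$. The first field converges to $\wW g_R$. The difference between the second field and $g_i(z/R)w_i$ is the gradient of an $a$-harmonic function in $B_{2^{J-1}}(z)$. By \eqref{e:twoscale} and the sublinearity of $\Psi$, its mean square over this ball tends to zero. By \eqref{e:mv}, it tends to zero in $L^2(3Q_z)$.
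\end{proof}

\subsubsection{The central limit theorem}

From now on $G$ is the monochromatic wave and $\beta=d-1$. We show that the second chaos dominates, as it does for excursion areas at non-zero levels \cite{MW11}. In both \eqref{e:obs1} and \eqref{e:obs2}, $\Phi$ and all its derivatives are integrable. Hence $\widehat\Phi$ is continuous and decays rapidly.

\medskip\noindent\textit{Step 1. A stationary approximation of the derivative.}
We first work with $A_\eta$ and its own correctors, homogenised matrix and $\Phi$. All bounds in this step are uniform in $\eta$. Let
\begin{equation*}
M_{ij}=w_i\cdot A_\eta'(G)w_j\;.
\end{equation*}
Both observables have the form \eqref{e:F}, with $\sd'=(g',-\bar ag')$ and $\sd'=(0,f')$ respectively. By \eqref{e:uW}, each of the fields $w$ and $w'$ in \eqref{e:derivative} is either some $w_i$, or $\wW g_R$ with $g$ admissible.

In $3Q_z$, the difference estimated in Lemma~\ref{le:local} is a $(k,-\bar ak)$-field, where $k=g_R-g_R(z)=O(1/R)$. So Proposition~\ref{pr:key} applies to this difference. For $X=w'\cdot A_\eta'(G)w-\Phi_R:M$, we obtain
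\begin{equation}\label{e:X}
\Big\|P_1\int_{Q_z}|X|\,\Big\|_2\le
\begin{cases}C_NR^{-\alpha}\;,&|z|\le NR\;,\\ C\scal{z/R}^{-d}\;,&|z|>NR\;.\end{cases}
\end{equation}
In the second case we estimated the two terms of $X$ separately, using \eqref{e:pointwise}.

Choose a radial function $\varrho\in C_c^\infty(B_{1/2})$ with $\widehat\varrho=1$ on the unit sphere. Then $\varrho*G=G$, and $\varrho*h=h$ for all $h\in\hH$. Hence $\cC(\Phi_R:M)=\cC(\varrho*(\Phi_R:M))$. The difference between $\varrho*(\Phi_R:M)$ and $\Phi_R:(\varrho*M)$ also satisfies \eqref{e:X}. Set $U^\eta=P_1(\varrho*M)$. Then \eqref{e:derivative} and \eqref{e:sum} give
\begin{equation}\label{e:approx}
\big\|DP_1F_R-e^{-1}R^{-d}\cC(\Phi_R:U^\eta)\big\|_{L^2(\Omega;\hH)}\le\big(C_NR^{-\alpha}+CN^{-\beta/2}\big)R^{-\beta/2}\;.
\end{equation}

By Proposition~\ref{pr:key}, $U^\eta(0)$ is bounded in $L^2(\Omega)$. Fix a sequence $\eta\to0$ along which it converges weakly, and let $U$ be the stationary field generated by the limit. For fixed $R$, the observables converge in $L^2(\Omega)$ and the functions $\Phi$ converge in $L^1(\R^d)$. The operator $DP_1$ is bounded on $L^2(\Omega)$. By weak lower semicontinuity, \eqref{e:approx} therefore holds for $A$ itself, with $U$ in place of $U^\eta$.

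Put $U_q=e^qJ_qU$. Project \eqref{e:approx} onto the $q$-th chaos, and let $R\to\infty$ and then $N\to\infty$. For every $q\ge0$, we find
\begin{equation}\label{e:chaos}
DJ_{q+1}F_R=R^{-d}\cC(\Phi_R:U_q)+o(R^{-\beta/2})\qquad\text{in }L^2(\Omega;\hH)\;.
\end{equation}

\medskip\noindent\textit{Step 2. The variance.}
Let $m_q\in L^2(\fs^{\otimes q})$ be the spectral kernel of $U_q(0)$, and put $m=m_1$. The kernel of $U_q(x)$ is $e^{ix\cdot y}m_q$, where $y=\xi_1+\dots+\xi_q$. Since $\|\cC X\|_\hH^2=\int|\widehat X|^2\,d\fs$,
\begin{equation*}
R^{\beta}\,\E\big\|R^{-d}\cC(\Phi_R:U_q)\big\|^2_\hH=q!\int\bigg(R^{d-1}\int\big|\widehat\Phi\big(R(\xi+y)\big):m_q(\xi_1,\dots,\xi_q)\big|^2\,\fs(d\xi)\bigg)\,d\fs^{\otimes q}\;.
\end{equation*}
The expression in large brackets is $O(|m_q|^2)$. It tends to zero if $|y|\ne1$, and to $|S^{d-1}|^{-1}\int_{y^\perp}|\widehat\Phi:m_q|^2$ if $|y|=1$. For $q\ne1$, we have $|y|\ne1$ almost everywhere.

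Now use dominated convergence, \eqref{e:chaos} and the identity $\E\|DJ_qF\|^2_\hH=q\|J_qF\|_2^2$. We get
\begin{equation*}
R^\beta\|J_2F_R\|_2^2\to\Sigma(\Phi)\;,\qquad R^\beta\|J_qF_R\|_2^2\to0\quad\text{for }q\ge1,\ q\ne2\;.
\end{equation*}
By \eqref{e:tail}, it follows that $\|F_R-\E F_R-J_2F_R\|_2=o(R^{-\beta/2})$.

\medskip\noindent\textit{Step 3. Normality.}
We can write $J_2F_R=\sum_jb_j(Z_j^2-1)$, where the $Z_j$ are independent standard Gaussians and the $2b_j$ are the eigenvalues of $D^2J_2F_R$. By Lyapunov's theorem, it suffices to show that this operator has norm $o(R^{-\beta/2})$. By \eqref{e:chaos}, we may replace it by the bilinear form
\begin{equation*}
(h,h')\mapsto R^{-d}\int h\,\Phi_R:Th'\;,\qquad Th'(x)=\E\big[U_1(x)I(h')\big]\;.
\end{equation*}
Here $T$ is the Fourier multiplier with symbol $m$. Split $m=m'+m''$, where $m'=m\mathbf 1_{|m|\le N}$, and let $h,h'$ be unit vectors.

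The multiplier $m'$ is bounded on $\hH$, so its contribution is $O(NR^{-\beta})$ by \eqref{e:CM}. The multiplier $m''$ maps $\hH$ to $L^\infty$ with norm at most $\|m''\|_{L^2(\fs)}$. Its contribution is $O(\|m''\|_{L^2(\fs)}R^{-\beta/2})$, again by \eqref{e:CM}. Letting $R\to\infty$ and then $N\to\infty$ gives the required bound. Convergence of moments follows from \eqref{e:main}. This proves Theorem~\ref{thm:wave}(i).

\subsubsection{The lower bounds}

Let $A$ be as in Theorem~\ref{thm:wave}(ii), and regard it as a scalar. We claim that the real symmetric matrix $\bar m=\int m\,d\fs=\E[U_1(0)G(0)]$ is definite.

Let $e\ne0$, and let $w_e^\eta=e+\nabla\phi_e^\eta$ be the corrector field of $A_\eta(G)$ in the direction $e$. By stationarity and $\varrho*G=G$,
\begin{equation*}
e\cdot\bar me=\lim_{\eta\to0}\E\big[G\,A'_\eta(G)\,|w_e^\eta|^2\big]\;.
\end{equation*}
Since $\ell_1<0<\ell_2$, for small $\eta$ the function $sA_\eta'(s)$ has the sign of $a_2-a_1$, and $|sA'_\eta(s)|\gtrsim|A'_\eta(s)|$. So if $e\cdot\bar me=0$, then $\E[|A'_\eta(G)||w_e^\eta|^2]\to0$. The corrector equation gives
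\begin{equation*}
\E|\nabla\cdot w_e^\eta|=\E\Big|\frac{A'_\eta(G)}{A_\eta(G)}\nabla G\cdot w_e^\eta\Big|\lesssim\E\big[|A'_\eta(G)||\nabla G|^2\big]^{1/2}\,\E\big[|A'_\eta(G)||w_e^\eta|^2\big]^{1/2}\;.
\end{equation*}
The first factor is bounded because $G(0)$ and $\nabla G(0)$ are independent. Hence the limit $w_e$ is divergence-free. It is also a stationary ergodic gradient, so it equals its mean $e$. Then $\nabla\cdot(ae)=0$, which means that $a$ is constant in the direction $e$. This is impossible, since $(G(0),G(e))$ has a positive density on $\R^2$. The claim follows.

Suppose that $\widehat\Phi(0)=\int\Phi$ is positive semi-definite and non-zero. Then $\widehat\Phi(0):\bar m\ne0$, so $\widehat\Phi(0):m(\xi)\ne0$ on a set of positive measure. By continuity of $\widehat\Phi$, we get $\Sigma(\Phi)>0$.

Apply this to \eqref{e:obs1} with $i=1$ and $g'=\varphi e_1$, where $\int\varphi=1$. Since $(a-\bar a)w_1=\nabla\cdot\sigma_1-\bar a\nabla\phi_1$, for large $R$ and any $N\ge1$ we have
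\begin{equation*}
R^{-\beta}\lesssim\int|\widehat\varphi(Rk)|^2\,\nu(dk)\lesssim\nu(B_{N/R})+N^{-1}R^{-\beta}\;.
\end{equation*}
The second inequality uses \eqref{e:nu} and the rapid decay of $\widehat\varphi$. Choosing $N$ large shows that $\nu(B_\rho)\gtrsim\rho^\beta$ for small $\rho$, with a constant depending on $A$.

By \eqref{e:increment}, the left side of \eqref{e:lower} is comparable to \eqref{e:layer}. This proves \eqref{e:lower}. For $d\le3$ that quantity is unbounded, which excludes a stationary square integrable $\Psi$. For $d\ge4$, one exists by Theorem~\ref{thm:rate}.

Finally, let $d=2$ and take $f'=f$ in \eqref{e:obs2}. Then $\int\Phi=\int\nabla\bar u\otimes\nabla\bar u\ne0$, so the variance of $\int f\cdot\nabla u_\eps$ is of order $\eps$. For every constant $b$,
\begin{equation*}
\int f\cdot\nabla(u_\eps-\bar u)=-\int(\nabla\cdot f)(u_\eps-\bar u-b)\;.
\end{equation*}
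The second term in \eqref{e:rate} is therefore at least a constant times $\eps$. This completes the proof of Theorem~\ref{thm:wave}. \qed

\appendix
\section{Proof of the regularity bounds in Section~\ref{sec:reg}}\label{sec:appendix}

We use the Gaussian isoperimetric inequality \cite{Bor75} in the following form. If $\P(E)\ge\frac14$, then $E+\{h:\|h\|_\hH\le u\}$ has probability at least $1-Ce^{-u^2/C}$.

\begin{proof}[Proof of Lemma~\ref{le:conc}]
Let $u=R^{s/2}$ and $\delta=R^{-(\beta-s)/3}$. By \eqref{e:osc} and Markov's inequality, for large $C$ the event
\begin{equation*}
E=\Big\{\int\scal{x}^{-d-1}o_\delta(G(Rx))\,dx\le C\delta\Big\}
\end{equation*}
has probability at least $\frac34$. We have $|A(G+h)-A(G)|\le o_\delta(G)+\delta^{-2}h^2$, and \eqref{e:CM} gives
\begin{equation*}
\int\scal{x}^{-d-1}h(Rx)^2\,dx\lesssim R^{-\beta}\|h\|_\hH^2\;.
\end{equation*}
Since $\delta^{-2}u^2R^{-\beta}=\delta$, it follows that
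\begin{equation*}
|\Theta_R(G+h)-\Theta_R(G)|\lesssim\delta^{\alpha_0}\qquad\text{for }G\in E\text{ and }\|h\|_\hH\le2u\;.
\end{equation*}

Let $b$ be a median of $\Theta_R$. The sets $E\cap\{\Theta_R\le b\}$ and $E\cap\{\Theta_R\ge b\}$ both have probability at least $\frac14$. Outside an event of probability $Ce^{-R^s/C}$, the field $G$ is within $\hH$-distance $u$ of both sets. For such $G$ and every $\|h\|_\hH\le1$, we get $|\Theta_R(G+h)-b|\lesssim\delta^{\alpha_0}$. Since $\Theta$ has bounded oscillation, we may replace $b$ by $\E\Theta_R$.
\end{proof}

The proof of Proposition~\ref{pr:lip} follows the scheme of \cite{AL87,AS16}, which is a harmonic approximation at each scale followed by an iteration. As in \cite{GNO20}, the approximation is controlled through a massive corrector.

\begin{proof}[Proof of Proposition~\ref{pr:lip}]
\textit{Step 1. The massive corrector.}
For a coefficient field $a$, let $\chi_i$ be the unique solution, uniformly locally in $H^1$, of
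\begin{equation*}
\chi_i=\nabla\cdot y_i\;,\qquad y_i=a(e_i+\nabla\chi_i)\;.
\end{equation*}
The energy estimate with weights $e^{-|x-x_0|/C}$ and \eqref{e:meyers} give
\begin{equation*}
\sup_{x_0}\big(\|\chi_i\|_{L^2(B_1(x_0))}+\|\nabla\chi_i\|_{L^{p_0}(B_1(x_0))}\big)\lesssim1\;.
\end{equation*}
Write $X(a)=(\chi_i,y_i)_{i\le d}$. The same weighted estimate for the difference of two solutions, followed by H\"older's inequality, gives
\begin{equation}\label{e:stability}
\|X(a)-X(\tilde a)\|_{L^2(B_1)}\lesssim\dist(a,\tilde a)^\theta\;.
\end{equation}

Now take $a=A(G(R\,\cdot))$. By stationarity, $\E\chi_i=0$ and $\E y_i=b_Re_i$ for a constant matrix $b_R$. Moreover,
\begin{equation*}
e_j\cdot b_Re_i=\E\big[(e_j+\nabla\chi_j)\cdot a(e_i+\nabla\chi_i)+\chi_i\chi_j\big]\;.
\end{equation*}
Thus $b_R$ is symmetric and $\lambda\Id\le b_R\le C\,\Id$. Set $\eE_R=\|X-\E X\|_{H^{-1}(B_1)}$.

By \eqref{e:stability} and Lemma~\ref{le:conc}, the pairing of $X$ with any unit vector of $L^2(B_1)$ has variance $O(R^{-\alpha})$. Expanding in the Dirichlet eigenfunctions of $B_1$ gives $\E\eE_R^2\lesssim nR^{-\alpha}+n^{-2/d}$ for every $n\ge1$. So $\E\eE_R\lesssim R^{-\alpha}$, with a smaller $\alpha$. Applying Lemma~\ref{le:conc} to $\eE_R$ itself, we obtain
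\begin{equation*}
\P(\eE_R^*>CR^{-\alpha})\le Ce^{-R^s/C}\;.
\end{equation*}
Let $r\ge1$ be the least dyadic number such that $\eE_R\le CR^{-\alpha}$ for all dyadic $R\ge r$. A union bound gives the stated tail for $r^*$.

\medskip\noindent\textit{Step 2. Harmonic approximation.}
We keep the rescaled coefficient and drop the index $R$. Let $u$ be $a$-harmonic in $B_1$. We use Tartar's oscillating test functions \cite{Tar09}. For $\zeta\in C_c^\infty(B_{3/4})$, test the equation for $u$ with $\zeta\chi_i$, and the equation for $\chi_i$ with $\zeta u$. This gives
\begin{equation*}
\int\zeta\,e_i\cdot(a-b)\nabla u=\int\chi_i\nabla\zeta\cdot a\nabla u-\int u\nabla\zeta\cdot(y_i-be_i)-\int\zeta u\chi_i\;.
\end{equation*}
Interpolation between $H^{-1}$ and $H^1$ shows that $\|\chi_i\|_{L^2(B_{3/4})}\lesssim\eE^{1/2}$. By Caccioppoli's inequality, the right side is therefore $O(\eE^{1/2}\|\zeta\|_{C^2}\|u\|_{L^2(B_1)})$.

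Let $u_\ell$ be a mollification of $u$ at scale $\ell<\frac14$. We take for $\zeta$ the translates of the mollifier. It follows that in $B_{1/2}$, $\nabla\cdot b\nabla u_\ell$ is the divergence of a field bounded by $C\ell^{-d-2}\eE^{1/2}\|u\|_{L^2(B_1)}$. Let $\tilde u$ be the $b$-harmonic function in $B_{1/2}$ with boundary values $u_\ell$. Then
\begin{equation*}
\|u-\tilde u\|_{L^2(B_{1/2})}\lesssim\big(\ell+\ell^{-d-2}\eE^{1/2}\big)\|u\|_{L^2(B_1)}\;.
\end{equation*}
We optimise in $\ell$, and apply the result to $u$ minus its mean. This gives a $b$-harmonic $\tilde u$ with
\begin{equation}\label{e:harmonic}
\|u-\tilde u\|_{L^2(B_{1/2})}\lesssim\eE^{1/(2d+6)}\Big\|u-\fint_{B_1}u\Big\|_{L^2(B_1)}\;.
\end{equation}

\medskip\noindent\textit{Step 3. Iteration.}
Return to the original scale, and let $u$ be $a$-harmonic in $B_R$. Let
\begin{equation*}
H(\rho)=\rho^{-1}\inf_{l\text{ affine}}\Big(\fint_{B_\rho}|u-l|^2\Big)^{1/2}\;,
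\end{equation*}
and let $T(\rho)$ be the norm of the slope of the minimiser. We combine \eqref{e:harmonic} with the interior $C^2$ estimate for $b_\rho$-harmonic functions. For a sufficiently small dyadic constant $\vartheta$ and all dyadic $\rho\in[r,R]$, this gives
\begin{equation*}
H(\vartheta\rho)\le\tfrac12H(\rho)+C\rho^{-\alpha}\big(H(\rho)+T(\rho)\big)\;,\qquad T(\vartheta\rho)\le T(\rho)+C_1H(\rho)\;.
\end{equation*}
So $T+2C_1H$ grows by at most a factor $1+C\rho^{-\alpha}$ when $\rho$ is replaced by $\vartheta\rho$. The product of these factors over dyadic $\rho\ge1$ converges.

We start from the largest dyadic radius not exceeding $R$, where $H+T$ is controlled by Poincar\'e's inequality. We obtain $H(\rho)+T(\rho)\lesssim(\fint_{B_R}|\nabla u|^2)^{1/2}$ for all $r\le\rho\le R$. Caccioppoli's inequality concludes the proof.
\end{proof}

The last lemma is a consequence of \eqref{e:mv}, by the dyadic and duality arguments of \cite{GNO21}.

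\begin{proof}[Proof of Lemma~\ref{le:pointwise}]
The bound on $w_i$ follows from \eqref{e:mv} and the ergodic theorem, on letting the outer radius tend to infinity.

Next, let $(g,f)$ be any $L^2$ datum supported in $B_{\rho'}$, and let $\rho\ge\rho'$. Write $w[(g,f)]=g+\nabla v$ and $k=\mathbf 1_{B_\rho^c}\nabla v$, and let $\nabla u=w[(0,k)]$. Then $u$ is $a$-harmonic in $B_\rho$, $\|\nabla u\|_{L^2}\lesssim\|k\|_{L^2}$, and
\begin{equation}\label{e:duality}
\|k\|_{L^2}^2=-\int\nabla u\cdot a\nabla v=\int\nabla u\cdot(ag+f)\lesssim\|(g,f)\|_{L^2}\,\|\nabla u\|_{L^2(B_{\rho'})}\;.
\end{equation}
Suppose that $\sd$ is supported in $B_N$, with $N\ge10d$. For $\rho\ge NR$, \eqref{e:exterior} follows from \eqref{e:duality} and \eqref{e:mv}. For smaller $\rho$ it follows from the energy estimate.

If $|z|\ge2NR$, then $w[\sd_R]$ is the gradient of an $a$-harmonic function in $B_{|z|/2}(z)$. In this case \eqref{e:pointwise} follows from \eqref{e:mv} and \eqref{e:exterior}.

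If $|z|<2NR$, choose $J$ with $3NR\le2^J<6NR$, and the least $j_0$ with $3Q_z\subset B_{2^{j_0}}(z)$. Write $B^j=B_{2^j}(z)$ and decompose
\begin{equation*}
\sd_R=\sd_R(z)\mathbf 1_{B^J}+\big(\sd_R-\sd_R(z)\big)\mathbf 1_{B^{j_0}}+\sum_{j_0<j\le J}\big(\sd_R-\sd_R(z)\big)\mathbf 1_{B^j\setminus B^{j-1}}\;.
\end{equation*}
The field generated by the first term is the gradient of an $a$-harmonic function in $B^J$. By \eqref{e:mv}, its norm in $L^2(3Q_z)$ is $O(r_z^{d/2})$. The second term contributes $O(1/R)$, by the energy estimate. The field generated by the $j$-th term of the sum is the gradient of an $a$-harmonic function in $B^{j-1}$, and it contributes $O(r_z^{d/2}2^j/R)$. Summing these bounds gives \eqref{e:pointwise}.
\end{proof}

\begin{thebibliography}{BMM23}
\small

\bibitem[AH76]{AH76} S.~Agmon and L.~H\"ormander. Asymptotic properties of solutions of differential equations with simple characteristics. \emph{J. Analyse Math.} 30 (1976).

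\bibitem[AK22]{AK22} S.~Armstrong and T.~Kuusi. Elliptic homogenization from qualitative to quantitative. arXiv:2210.06488.

\bibitem[AKM19]{AKM19} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.

\bibitem[AL87]{AL87} M.~Avellaneda and F.-H.~Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem[AM16]{AM16} S.~Armstrong and J.-C.~Mourrat. Lipschitz regularity for elliptic equations with random coefficients. \emph{Arch. Ration. Mech. Anal.} 219 (2016).

\bibitem[AS16]{AS16} S.~Armstrong and C.~Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem[Ber87]{Ber87} N.~F.~Berk. Scattering properties of a model bicontinuous structure with a well defined length scale. \emph{Phys. Rev. Lett.} 58 (1987).

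\bibitem[BMM23]{BMM23} D.~Beliaev, M.~McAuley and S.~Muirhead. A covariance formula for the number of excursion set components of Gaussian fields and applications. arXiv:2303.07823.

\bibitem[BMR20]{BMR20} D.~Beliaev, S.~Muirhead and A.~Rivera. A covariance formula for topological events of smooth Gaussian fields. \emph{Ann. Probab.} 48 (2020).

\bibitem[Bor75]{Bor75} C.~Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30 (1975).

\bibitem[Cah65]{Cah65} J.~W.~Cahn. Phase separation by spinodal decomposition in isotropic systems. \emph{J. Chem. Phys.} 42 (1965).

\bibitem[CGT82]{CGT82} J.~Cheeger, M.~Gromov and M.~Taylor. Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. \emph{J. Differential Geom.} 17 (1982).

\bibitem[DFG22]{DFG22} M.~Duerinckx, J.~Fischer and A.~Gloria. Scaling limit of the homogenization commutator for Gaussian coefficient fields. \emph{Ann. Appl. Probab.} 32 (2022). arXiv:1910.04088.

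\bibitem[DG20]{DG20} M.~Duerinckx and A.~Gloria. Multiscale functional inequalities in probability: constructive approach. \emph{Ann. H. Lebesgue} 3 (2020).

\bibitem[DGO20]{DGO20} M.~Duerinckx, A.~Gloria and F.~Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377 (2020).

\bibitem[FO17]{FO17} J.~Fischer and F.~Otto. Sublinear growth of the corrector in stochastic homogenization: optimal stochastic estimates for slowly decaying correlations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 5 (2017).

\bibitem[GNO20]{GNO20} A.~Gloria, S.~Neukamm and F.~Otto. A regularity theory for random elliptic operators. \emph{Milan J. Math.} 88 (2020).

\bibitem[GNO21]{GNO21} A.~Gloria, S.~Neukamm and F.~Otto. Quantitative estimates in stochastic homogenization for correlated coefficient fields. \emph{Anal. PDE} 14 (2021). Numbering as in arXiv:1910.05530.

\bibitem[GO11]{GO11} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).

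\bibitem[GO15]{GO15} A.~Gloria and F.~Otto. The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations. arXiv:1510.08290.

\bibitem[Koz79]{Koz79} S.~M.~Kozlov. The averaging of random operators. \emph{Mat. Sb.} 109 (1979).

\bibitem[Mey63]{Mey63} N.~G.~Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).

\bibitem[MW11]{MW11} D.~Marinucci and I.~Wigman. On the area of excursion sets of spherical Gaussian eigenfunctions. \emph{J. Math. Phys.} 52 (2011).

\bibitem[NS98]{NS98} A.~Naddaf and T.~Spencer. Estimates on the variance of some homogenization problems. Preprint, 1998.

\bibitem[Nua06]{Nua06} D.~Nualart. \emph{The Malliavin calculus and related topics}. Second edition, Springer, 2006.

\bibitem[PV81]{PV81} G.~Papanicolaou and S.~R.~S.~Varadhan. Boundary value problems with rapidly oscillating random coefficients. In \emph{Random fields (Esztergom, 1979)}, North-Holland, 1981.

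\bibitem[RT95]{RT95} A.~P.~Roberts and M.~Teubner. Transport properties of heterogeneous materials derived from Gaussian random fields: bounds and simulation. \emph{Phys. Rev. E} 51 (1995).

\bibitem[Sik04]{Sik04} A.~Sikora. Riesz transform, Gaussian bounds and the method of wave equation. \emph{Math. Z.} 247 (2004).

\bibitem[Tar09]{Tar09} L.~Tartar. \emph{The general theory of homogenization}. Springer, 2009.

\bibitem[Weg81]{Weg81} F.~Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B} 44 (1981).

\end{thebibliography}

\end{document}
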